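\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}

\begin{document}

\title{Many Einstein metrics on high-dimensional spheres \\ by way of a parabolic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Parabolic equations can be viewed as limits of elliptic equations in a growing number of dimensions.
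We use this correspondence with shrinking Ricci solitons on the parabolic side and Einstein metrics on the elliptic side.
We prove that for every large $n$, even or odd, the sphere $S^n$ carries at least $c\log n$ pairwise non-homothetic Einstein metrics of cohomogeneity one, where $c>0$ is an absolute constant.
In particular, the number of Einstein metrics on even-dimensional spheres tends to infinity with the dimension.
The same argument produces infinitely many Einstein metrics on $S^\ell\times N$ for every $\ell\ge5$ and every closed positive Einstein manifold $N$ of dimension between two and six.
The proofs use no computer assistance.
\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the number of Einstein metrics on a sphere of large dimension.
We approach this elliptic question through a parabolic one.
The guiding idea, that a parabolic equation is the limit of elliptic equations posed in more and more variables, goes back to Perelman \cite[Section 6]{Per}.
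Davey \cite{Dav} and Davey and Smit Vega Garcia \cite{DS} turned it into a method for deriving parabolic theorems from elliptic ones.
In their work, the added variables enter through a weighted Laplacian, and the elliptic equation differs from the parabolic one by terms that vanish as the dimension grows.
Here we pass information in the other direction.
We analyze the limiting equation, which describes self-similar Ricci flows, and we deduce the existence of exact Einstein metrics in each large dimension.

The first non-round Einstein metrics on spheres were found by Jensen \cite{Jen} and by Bourguignon and Karcher \cite{BK}.
Ziller \cite{Zil} showed that there are no other homogeneous ones.
In odd dimensions, Sasakian geometry has produced a large supply \cite{BGK}, \cite{GK}, and every odd-dimensional sphere of dimension at least five carries infinitely many families \cite{LST}.
These methods do not apply in even dimensions.
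B\"ohm \cite{Boh} constructed infinite sequences of Einstein metrics on $S^5,\dots,S^9$, and further examples were found on $S^6$ by Foscolo and Haskins \cite{FH} and on $S^8$ by Chi \cite{Chi}.
Nienhaus and Wink \cite{NW} obtained three metrics on $S^{10}$.
With computer assistance, Buttsworth and Hodgkinson \cite{BH} obtained one on $S^{12}$, and Wang \cite{Wan} found examples on $S^{11}$, $S^{12}$ and $S^{13}$.
The largest even dimension reached in these works is twelve.

B\"ohm's sequences come from an oscillation around the Ricci-flat cone over $S^a\times S^b$, and this oscillation is present only when $a+b\le8$.
This suggests that Einstein metrics might become scarce on even-dimensional spheres of high dimension.
Indeed, it is conjectured in \cite[Conjecture B]{NW} that only finitely many of these spheres have a non-round Einstein metric of cohomogeneity one.

Our main result, Theorem \ref{T:spheres}, shows that the number of such metrics instead tends to infinity.
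For all large $n$, the sphere $S^n$ carries at least $c\log n$ pairwise non-homothetic Einstein metrics of cohomogeneity one.
This is a much stronger conclusion than the failure of the conjecture, and to the best of our knowledge it is new.

The metrics come from the following observation.
Write $S^n$ as the join of $S^a$ and $S^{4m+3}$, where $2\le a\le5$, and regard $S^{4m+3}$ as an $S^3$-bundle over $\HP^m$.
We let the $4m$ directions of $\HP^m$ play the role of the added variables.
As $m\to\infty$, the Einstein equation becomes the equation for a shrinking Ricci soliton on $\R^{a+1}\times S^3$.
Since $a+3\le8$, B\"ohm's oscillation occurs in this limit, however large $n$ is.
Angenent and Knopf \cite{AK} used the same oscillation to construct infinite sequences of shrinking solitons on such spaces, and their paper and B\"ohm's are the closest to ours.
We do not use their existence theorem, because we need a construction that is stable under perturbation.
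We use instead a shooting argument in the style of Wa\.zewski, which also controls the distant region where the soliton approximation fails and $S^{4m+3}$ shrinks to a point.
The twisting of the Hopf bundle is what makes the resulting manifold a sphere.

Our second result, Theorem \ref{T:products}, comes from using a round sphere for the added variables, without any twisting.
It gives infinitely many Einstein metrics on $S^\ell\times N$ whenever $\ell\ge5$ and $N$ is a closed positive Einstein manifold with $2\le\dim N\le6$.
The sequences on products of spheres due to B\"ohm \cite{Boh}, and more recently to Siffert \cite{Sif}, have total dimension at most nine.

On a fixed sphere, our argument gives only finitely many metrics, for a reason explained in Remark \ref{R:finite}.
We do not decide whether an even-dimensional sphere of dimension at least ten has infinitely many.

The remaining sections are arranged as follows.
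Section \ref{S:transform} writes the Einstein equation as a perturbation of the soliton equation.
Section \ref{S:closing} gives a criterion for a solution to close up smoothly.
Section \ref{S:cone} studies solutions near the cone, and Section \ref{S:shoot} contains the shooting argument.
The theorems on spheres and on products are proved in Sections \ref{S:spheres} and \ref{S:products}.
Computations and the analysis of singular points are collected in Appendix \ref{App}.

\section{Einstein-to-soliton transformations}
\label{S:transform}

In this section, we introduce our two families of metrics and rewrite the Einstein equation so that the number of added dimensions appears as a regular parameter.

Fix integers $a,b\ge2$ with $d:=a+b\le8$.
Let $p\ge2$ be an integer, and set $\eps=1/p$ and $n=d+p+1$.
We consider $n$-dimensional metrics of the form
\begin{equation}
\label{metric}
g=dt^2+f_0(t)^2g_{S^a}+f_1(t)^2g_1+f_2(t)^2g_2,
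\end{equation}
where $g_{S^a}$ is the unit round metric.

In the \emph{product case}, $g_1$ is a metric on a closed $b$-manifold $N$ with $\Ric=(b-1)g_1$, and $g_2$ is the unit round metric on $S^p$.
We set
\[
\rho=0,\qquad r_2=\frac{p-1}{f_2^2}.
\]
In the \emph{Hopf case}, $b=3$ and $p=4m$.
Here $g_1$ and $g_2$ are the vertical and horizontal parts of the unit round metric for the fibration $S^{4m+3}\to\HP^m$, and we set
\[
\rho=\frac{pf_1^2}{f_2^4},\qquad r_2=\frac{p+8}{f_2^2}-6\eps\rho.
\]
In both cases, let
\[
r_0=\frac{a-1}{f_0^2},\qquad r_1=\frac{b-1}{f_1^2}+\rho,\qquad L_i=\frac{f_i'}{f_i},\qquad \xi=aL_0+bL_1+pL_2.
\]
The numbers $r_i$ are the Ricci eigenvalues of a level set of $t$, and $\xi$ is its mean curvature.
It is standard that $\Ric g=\La g$ if and only if
\begin{equation}
\label{Einstein}
L_i'=-\xi L_i+r_i-\La\quad(i=0,1,2),\qquad \xi'=-aL_0^2-bL_1^2-pL_2^2-\La;
\end{equation}
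see \cite{EW}, and \cite[Section 2]{Chi} for the Hopf case.

To prepare for the limit $p\to\infty$, we replace $f_2$ by the quantities
\[
w=pL_2,\qquad Q=p(r_2-\La).
\]
Then $\xi=aL_0+bL_1+w$, and we are led to the system
\begin{equation}
\label{system}
\begin{aligned}
L_i'&=-\xi L_i+r_i-\La\quad(i=0,1), & w'&=-\xi w+Q,\\
Q'&=-2w(\eps Q+\La)-12\rho(L_1-\eps w), & \rho'&=(2L_1-4\eps w)\rho
\end{aligned}
\end{equation}
for the unknowns $f_0,f_1,w,Q,\rho$.
It makes sense for every real $\eps$, including $\eps=0$.
We always assume that $b=3$ or $\rho\equiv0$.

\begin{lem}[Reduction Lemma]
\label{L:reduction}
For solutions of \eqref{system}, the equation
\begin{equation}
\label{riccati}
\xi'=-aL_0^2-bL_1^2-\eps w^2-\La
\end{equation}
is equivalent to the constraint
\begin{equation}
\label{constraint}
\xi^2-aL_0^2-bL_1^2-\eps w^2=ar_0+br_1+Q-(d-1)\La,
\end{equation}
and the difference $\mathcal C$ of the two sides of \eqref{constraint} satisfies $\mathcal C'=-2\xi\mathcal C$.
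A metric \eqref{metric} satisfies \eqref{Einstein} if and only if the associated functions satisfy \eqref{system} and \eqref{riccati} with $\eps=1/p$.
\end{lem}

This computation is carried out in Appendix \ref{App}.
When $\eps=0$ and $\rho=0$, equations \eqref{system} and \eqref{riccati} say that $\bar g=dt^2+f_0^2g_{S^a}+f_1^2g_1$ satisfies $\Ric\bar g+\nabla^2P=\La\bar g$, where $P'=-w$.
In the product case, this is the familiar relation between Einstein warped products and Ricci solitons \cite{KK}, \cite{CSW}.
The table summarizes the correspondence.
\[
\begin{array}{l|ll}
 & \text{Elliptic} & \text{Parabolic}\\ \hline\hline
\text{Parameter} & \eps=1/p & \eps=0\\
\text{Dimension} & d+p+1 & d+1\\
\text{Equation} & \Ric g=\La g & \Ric\bar g+\nabla^2P=\La\bar g\\
\text{Weight} & f_2^{\,p} & e^{-P}
\end{array}
\]

We start our solutions at a point where $S^a$ collapses.
The next lemma is also proved in Appendix \ref{App}.

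\begin{lem}[Initial Value Lemma]
\label{L:ivp}
Given $\al>0$ and real numbers $\eps,\La,Q_0,\rho_0$, system \eqref{system} has a solution near $t=0$ for which $f_0/t$, $f_1$, $w/t$, $Q$ and $\rho$ are analytic functions of $t^2$ and
\[
f_0'(0)=1,\qquad f_1(0)=\al,\qquad Q(0)=Q_0,\qquad\rho(0)=\rho_0.
\]
These analytic functions depend continuously on the data, and the solution satisfies \eqref{constraint}.
\end{lem}

Unless stated otherwise, we now take $\La=1$ and $Q_0=-(d+1)\be$, and we choose $f_2(0)$ so that $r_2(0)=1+\eps Q_0$.
In the product case, this is possible when $(d+1)\eps\be<1$.
In the Hopf case, the condition is a quadratic equation for $p/f_2(0)^2$.
For bounded $\al,\be$ and large $p$, we take the root that equals $1+O(\eps)$.
The choice of $f_2(0)$ determines $\rho_0$.

We call the maximal solution with these data the \emph{solution with parameters $(\al,\be)$}, and we define $f_2$ by $f_2'=\eps wf_2$.
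The expressions for $\rho$ and $Q$ in terms of $f_1$ and $f_2$ then hold for all $t$, since both sides solve the same linear equations with the same initial values.
Thus \eqref{metric} is an Einstein metric, and it is smooth across $t=0$ by the parity of the $f_i$.

Finally, we separate the size of the first two factors from their shape.
Define $f$ and $\vp$ by
\[
f_0=\sqrt{\tfrac{a-1}{d-1}}\,fe^{b\vp/d},\qquad f_1=\sqrt{\tfrac{b-1}{d-1}}\,fe^{-a\vp/d}.
\]
With $L=f'/f$ and $\psi=f\vp'$, we have $\xi=dL+w$ and $\vp'=L_0-L_1$.
Let
\[
F(\vp)=e^{2a\vp/d}-e^{-2b\vp/d},\qquad \sigma=\frac{ab}{d^2(d-1)},\qquad E=\frac{ae^{-2b\vp/d}+be^{2a\vp/d}}{d}+\sigma\psi^2.
\]
As a function of $(\vp,\psi)$, the energy $E$ is proper, and it attains its minimum value $1$ only at the origin.
It is a form of the Lyapunov function in \cite{Boh}.

\begin{lem}[Shape Lemma]
\label{L:shape}
Solutions of \eqref{system} and \eqref{constraint} satisfy
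\begin{align}
\vp''&=-\xi\vp'-(d-1)f^{-2}F(\vp)-\rho,\label{shape}\\
E'&=-2\sigma f^2\vp'\big((\xi-L)\vp'+\rho\big),\label{energy}\\
(f')^2&=E+\frac{f^2\big(b\rho+Q-(d-1)\La-(1-\eps)w^2\big)-2d\,ff'w}{d(d-1)}.\label{size}
\end{align}
In terms of a variable $s$ with $ds=dt/f$, equation \eqref{shape} reads
\begin{equation}
\label{planar}
\frac{d\vp}{ds}=\psi,\qquad\frac{d\psi}{ds}=-\big((d-1)f'+wf\big)\psi-(d-1)F(\vp)-f^2\rho.
\end{equation}
\end{lem}

\section{Closing conditions}
\label{S:closing}

Here we describe a region of phase space with two properties.
A solution can leave it only transversally, and a solution that never leaves it defines a metric on a closed manifold.

In the product case, set
\[
\Delta=L_1,\qquad U=1,\qquad V=1-r_1.
\]
In the Hopf case, let $q=f_1^2/f_2^2$ and set
\[
\Delta=L_1-L_2,\qquad U=\frac{(p+6)(1-q)}{f_2^2},\qquad V=r_2-r_1=U\Big(1-\frac{2}{(p+6)q}\Big).
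\]
In both cases $\Delta'=-\xi\Delta-V$.
Define
\[
x=-\xi L_0,\qquad y=-\xi\Delta/U.
\]
By \eqref{riccati} we have $\xi'\le-1$, so there is at most one time $t_*$ with $\xi(t_*)=-10$.

\begin{defn}[Trapped solutions]
A solution \emph{enters} if $t_*$ exists and, at time $t_*$,
\[
(x,y)\in(0,2)^2,\qquad r_0<1,\qquad0<V<U.
\]
Such a solution \emph{exits} if $(x,y)$ later reaches the boundary of the square $[0,2]^2$.
The first boundary point reached is its \emph{exit point}.
A solution that enters and does not exit is \emph{trapped}.
\end{defn}

\begin{lem}[Exit Lemma]
\label{L:exit}
For a solution that enters, the inequalities $r_0<1$ and $0<V<U$ persist up to and including the exit time.
At the exit point, $(x,y)$ crosses transversally every side of the square that contains this point.
Consequently, among solutions that enter, exiting is an open condition, and the exit point depends continuously on the parameters.
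\end{lem}

\begin{proof}
In the closed square $f_0$ is non-decreasing, so $r_0<1$ persists.
In the product case, the same applies to $f_1$ and $r_1$.
In the Hopf case, $0<V<U$ means that $2/(p+6)<q<1$.
We have $q'=2q\Delta$, and $0\le\Delta\le2U/|\xi|$, where $U$ is a locally bounded multiple of $1-q$.
Hence $q$ is non-decreasing and cannot reach $1$.

If $x=0$, then $x'=|\xi|(r_0-1)<0$.
If $y=0$, then $y'=-|\xi|V/U<0$.
If $x=2$, then
\[
\frac{x'}{x}=\frac{|\xi|'}{|\xi|}+|\xi|-\frac{|\xi|}{2}(1-r_0)>0.
\]
If $y=2$, then
\[
\frac{y'}{y}=\frac{|\xi|'}{|\xi|}+|\xi|-\frac{|\xi|V}{2U}-\frac{U'}{U}>\frac{pL_2^2}{|\xi|}+\frac{|\xi|}{2}-\frac{U'}{U}.
\]
In the product case $U'=0$.
In the Hopf case $U'/U\le-2L_2$, while the first two terms on the right add up to at least $\sqrt{2p}\,|L_2|\ge2|L_2|$.
Thus $y'>0$.
\end{proof}

\begin{prop}[Closing Proposition]
\label{P:closing}
A trapped solution defines a smooth metric with $\Ric g=g$.
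The underlying manifold is $S^n$ in the Hopf case and $S^{a+p+1}\times N$ in the product case.
\end{prop}

\begin{proof}
Let $T$ be the maximal time of existence, and let $\scal=ar_0+br_1+pr_2$.
Each $r_i$ is positive on $[t_*,T)$, since $q<1$ in the Hopf case.
The constraint can be written as
\begin{equation}
\label{constraint2}
aL_0^2+bL_1^2+pL_2^2+\scal=\xi^2+n-2.
\end{equation}
Thus the solution continues for as long as $\xi$ remains bounded.
From \eqref{riccati}, \eqref{constraint2} and the Cauchy--Schwarz inequality,
\[
\frac{\xi^2}{n-1}\le|\xi|'\le\xi^2+n-1.
\]
It follows that $T<\infty$ and $\xi\to-\infty$.
With $\tau=T-t$, it also follows that $\frac12\le\tau|\xi|\le n-1$ for small $\tau$.
Since $0<x<2$, we get $L_0=O(\tau)$, so $f_0$ has a finite positive limit.

In the product case, we likewise get $L_1=O(\tau)$, and $f_1$ has a finite positive limit.
In this case we set $D=p$ and call $f_2$ the collapsing function.

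In the Hopf case, we set $D=p+3$ and call $f_1$ and $f_2$ the collapsing functions.
By \eqref{constraint2}, the quantities $\tau L_i$ and $\tau^2r_i$ are bounded.
Therefore
\begin{equation}
\label{Delta}
\frac{d(\tau\Delta)}{d\log\tau}=(1-\tau|\xi|)\,\tau\Delta+\tau^2V
\end{equation}
is bounded.
The function $q$ increases to a limit $q_T\le1$, so $\Delta>0$ is integrable in $t$.
That is, $\tau\Delta$ is integrable with respect to $\log\tau$.
Since it is also Lipschitz in that variable, $\tau\Delta\to0$.

In both cases, we conclude that $L_i=\xi/D+o(\tau^{-1})$ for each collapsing function.
Then \eqref{riccati} gives $(1/|\xi|)'\to-1/D$.
Hence $\tau|\xi|\to D$ and $\tau L_i\to-1$ for these functions, and \eqref{constraint2} gives $\tau^2\scal\to D(D-1)$.
In the product case, this says that $f_2/\tau\to1$.
In the Hopf case,
\[
\scal=ar_0+f_2^{-2}\big(6/q+p(p+8)-3pq\big),
\]
so $\tau/f_2$ has a finite positive limit and $\tau^2V$ converges.
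By \eqref{Delta}, the limit of $\tau^2V$ is zero.
Since $q_T>2/(p+6)$, this forces $q_T=1$, and then $f_1/\tau\to1$ and $f_2/\tau\to1$.

By Lemma \ref{L:far}, these limits imply that $g$ extends smoothly across $t=T$, where the sphere $S^D$ collapses to a point.
At $t=0$ it is $S^a$ that collapses.
The union of the two standard pieces $B^{a+1}\times S^D$ and $S^a\times B^{D+1}$ is $S^{a+D+1}$, and in the product case there is an additional factor $N$.
\end{proof}

\section{Cone solutions}
\label{S:cone}

We will find trapped solutions when $\al$ is small.
This section identifies their limits as $\al\to0$.

In the product case, $p$ is fixed and we put $\eps_*=1/p$.
In the Hopf case, $p$ will tend to infinity and we put $\eps_*=0$.
In both cases, let $\nu=\eps-\eps_*$.
Constants may depend on $a$ and $b$, and on $p$ in the product case, but they never depend on $p$ in the Hopf case.

A \emph{cone solution} is a solution with $\eps=\eps_*$, $\La=1$ and $\vp\equiv\rho\equiv0$ such that, as $t\to0$,
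\[
f\to0,\qquad f'\to1,\qquad w=O(t),\qquad Q\to-(d+1)\be.
\]
In Appendix \ref{App} we check that there is exactly one for each $\be$.
For this solution, $f/t$, $w/t$ and $Q$ are analytic in $t^2$ and continuous in $\be$, and \eqref{constraint} holds.
For cone solutions, we use the definitions from the product case of Section \ref{S:closing}, so that $x=y=-\xi L$.
Set
\[
\be_0=\frac1{1+d\eps_*},\qquad\omega^2=\eps_*\be_0.
\]

\begin{lem}[Cone Lemma]
\label{L:cone}
There is an interval $J=[\be_0-\delta,\be_0+\delta]$, with $\delta>0$ and $0<\be<1/((d+1)\eps_*)$ on $J$, such that each cone solution with $\be\in J$ enters and has $r_0(t_*)=r_1(t_*)<0.8$.
For $\be=\be_0-\delta$ it exits transversally at $(0,0)$, and for $\be=\be_0+\delta$ it exits transversally at $(2,2)$.
\end{lem}

\begin{proof}
For $\be=\be_0$, the solution is $f=\omega^{-1}\sin\omega t$ and $w=-\be_0/L$, where we read $f=t$ if $\omega=0$.
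These are the functions of the round $n$-sphere when $\eps_*>0$ and of the Gaussian soliton when $\eps_*=0$.
At time $t_*$ we have $x=10L=\be_0-dL^2\in(0,1)$.
Since $p\ge2$ and $d\le8$,
\[
r_0(t_*)=(d-1)(\omega^2+L^2)\le\frac{d-1}{d+2}+0.07<0.8.
\]
Also $(d+1)\eps_*\be_0<1$.
By continuity, the first assertion holds for small $\delta$, and we may assume that $L>0>w$ on $(0,t_*]$ for all $\be\in J$.
These signs persist until the exit time, because $w=\xi-dL$.

Now let $\be\in J\setminus\{\be_0\}$, and define
\[
u=\frac{1-(f')^2}{f^2}-\omega^2,\qquad v=wL+\be_0-du.
\]
In Appendix \ref{App} we verify that $u(0)=(\be_0-\be)/d$, that $v(0)=0$, and that
\begin{equation}
\label{uv}
u'=2Lv,\qquad v'=-\big((d+1)L+(1+\eps_*)w\big)v-(1+d\eps_*)wu.
\end{equation}
An integrating factor shows that $v$ has the sign of $u$ for as long as $u$ keeps its sign, and then $|u|$ is increasing.
Hence $u$ and $v$ both have the sign of $\be_0-\be$ up to the exit time.
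If $\be<\be_0$, then $x=\be_0-v-du-dL^2<1$, so the solution cannot exit at $(2,2)$.
If $\be>\be_0$, then $-wL=\be_0-v-du>0$, so it cannot exit at $(0,0)$.

Suppose that it does not exit, and let $T$ be its maximal time.
On $[t_*,T)$ we have $0<L<2/|\xi|$ and $f$ is increasing, so $u$ and $v$ are bounded.
The coefficient of $v$ in \eqref{uv} equals $|\xi|-L-\eps_*w$, which is at least $|\xi|/2$.
Therefore $\int_{t_*}^T|\xi|\,dt<\infty$, and in particular $T<\infty$.
By \eqref{riccati} we have $|\xi|'\le C\xi^2$, so $\xi$ is bounded on $[t_*,T)$.
The solution then extends beyond $T$, which is a contradiction.
Transversality follows from the computations for $x=0$ and $x=2$ in Lemma \ref{L:exit}.
\end{proof}

We call the parameters \emph{admissible} if $\be\in J$ and $\nu\le\al$.
In the Hopf case, letting $\al\to0$ through admissible parameters forces $p\to\infty$.
The next lemma is a version of B\"ohm's convergence theorem \cite{Boh} that allows for the terms $w$ and $\rho$.

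\begin{lem}[Convergence Lemma]
\label{L:convergence}
There are constants $t_1,C>0$ with the following property.
For each $\eta\in(0,\frac1{10})$ there is $R\ge1$ such that, for all admissible parameters with $\al$ small enough,
\begin{equation}
\label{neck}
\frac t2\le f\le2t,\quad E\le1+\eta,\quad|(f')^2-E|\le Ct^2,\quad|w|\le Ct,\quad\rho\le C\nu\qquad\text{on }[R\al,t_1].
\end{equation}
The vector $(\vp,\psi)(R\al)$ converges to a non-zero vector as $\al\to0$.
Moreover, if $\al\to0$ and $\be\to\bar\be$ through admissible parameters, then the solutions converge to the cone solution with parameter $\bar\be$, smoothly on compact subsets of its open interval of existence.
\end{lem}

\begin{proof}
First consider the solution from Lemma \ref{L:ivp} with $\al=1$ and $\La=Q_0=\rho_0=0$.
It has $w\equiv0$, so \eqref{size} gives $f'=\sqrt E\ge1$.
Then \eqref{planar} is an autonomous planar system.
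By \eqref{energy}, $E$ is strictly decreasing along it wherever $\psi\ne0$.
Hence the solution exists for all $t>0$, and LaSalle's principle gives $(\vp,\psi)\to0$ and $f/t\to1$ as $t\to\infty$.
By uniqueness, $(\vp,\psi)$ never vanishes.
Choose $R$ so that $E(R)<1+\eta/2$ and $|f(R)/R-1|<\eta$ for this solution.

Dividing all lengths by $\al$ multiplies $\La$, $Q$ and $\rho$ by $\al^2$, and it leaves $\vp$, $\psi$ and $f'$ unchanged.
So the rescaled solutions converge on $[0,R]$ to the solution just described.
This proves the assertion about $(\vp,\psi)(R\al)$.
It also shows that $\xi>0$, $|L_1|\le C_R/\al$ and $\rho\le C_R\al^2$ on $(0,R\al]$.
For as long as $\xi>0$, the equation for $w$ gives
\begin{equation}
\label{wbound}
|w(t)|\le t\sup_{[0,t]}|Q|.
\end{equation}
The equation for $Q$ then shows that $Q=Q_0+o(1)$ on $[0,R\al]$.

Let $C_0=1+(d+1)\max J$.
Consider the largest interval $[R\al,t']\subset[R\al,t_1]$ on which
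\[
E\le2,\qquad\tfrac12\le f'\le2,\qquad|Q|\le C_0,\qquad|w|\le C_0t.
\]
On this interval, $t/2\le f\le2t$ and $L_0,L_1=O(1/t)$.
In the Hopf case $f_2^2/p=1+O(\eps)$, so in both cases $\rho\le C\nu t^2$.
If $t_1$ is small, independently of $\eta$, then $\xi>L>0$.
Equations \eqref{energy}, \eqref{size} and \eqref{system} now give
\[
E\le E(R\al)+C\nu,\qquad|(f')^2-E|\le Ct^2,\qquad|Q-Q_0|\le Ct^2+o(1).
\]
Together with \eqref{wbound}, these estimates strictly improve the four assumed bounds when $t_1$ and $\al$ are small.
Thus $t'=t_1$, and \eqref{neck} holds.

Every sequence of such solutions with $\al\to0$ has a subsequence that converges on compact subsets of $(0,t_1]$.
The limit has $\eps=\eps_*$ and $\rho=0$.
Since $\eta$ is arbitrary, it also has $E\equiv1$, and hence $\vp\equiv0$.
The estimates above show that it is the cone solution with parameter $\bar\be$.
Convergence beyond $t_1$ follows from continuous dependence on initial data.
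\end{proof}

In the Hopf case, $p/f_2^2=1+O(\eps)$, $q=O(\eps)$ and $L_2=O(\eps)$ on the compact intervals in this lemma.
Thus $U$, $V$, $x$ and $y$ converge to the corresponding quantities for the cone solution.
Since $J$ is compact, the last two lemmas have the following consequence.

\begin{cor}
\label{C:edges}
For admissible parameters with $\al$ small enough, the solution enters, and $r_0$ and $r_1$ are less than $0.8$ at time $t_*$.
If $\be=\be_0-\delta$, it exits at a point with $x+y<2$.
If $\be=\be_0+\delta$, it exits at a point with $x+y>2$.
\end{cor}

\section{Oscillation and shooting}
\label{S:shoot}

Corollary \ref{C:edges} controls the exit point in the direction of $x+y$.
To control it in the direction of $x-y$, we use the oscillation of $\vp$.
It is here that the bound $d\le8$ is essential.

\begin{lem}[Winding Lemma]
\label{L:winding}
There are constants $K\ge1$ and $c,C,\al_0>0$ with the following property.
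For each $p$, on the set of parameters with
\begin{equation}
\label{range}
\be\in J,\qquad0<\al\le\al_0,\qquad\nu\le\al^{4K},
\end{equation}
there is a continuous function $\Theta(\al,\be)$ such that
\[
(\vp,\psi)(t_*)=A\,(\sin\Theta,\cos\Theta)\quad\text{with}\quad A\ge\al^Kf(t_*),
\]
and
\begin{equation}
\label{winding}
c\log(1/\al)-C\le\Theta\le C\log(1/\al)+C.
\end{equation}
\end{lem}

\begin{proof}
Write the second equation in \eqref{planar} as $d\psi/ds=-h_1\psi-h_2\vp-f^2\rho$, where
\[
h_1=(d-1)f'+wf,\qquad h_2=(d-1)F(\vp)/\vp.
\]
Note that $F'(0)=2$.
The quadratic form
\begin{equation}
\label{form}
\cos^2\theta+h_1\sin\theta\cos\theta+h_2\sin^2\theta
\end{equation}
is positive definite when $h_1=d-1$ and $h_2=2(d-1)$, because $(d-1)^2<8(d-1)$.
By \eqref{neck}, we may therefore fix $\eta$, the corresponding $R$, and $t_2\le t_1$ so that \eqref{form} is bounded below by a positive constant on $[R\al,t_2]$.

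By Lemma \ref{L:convergence}, the coefficients $h_1$ and $h_2$ are uniformly bounded on $[R\al,t_*]$, and $f^2\rho\le C\nu$ there.
The $s$-length of $[R\al,t_2]$ is comparable to $\log(1/\al)$, while that of $[t_2,t_*]$ is bounded.

Let $A(t)=|(\vp,\psi)|$.
Then $dA/ds\ge-C(A+\nu)$, and $A(R\al)$ is bounded below by a positive constant.
It follows that
\[
A\ge c_1\al^{C_1}-\nu\qquad\text{on }[R\al,t_*],
\]
with constants that are uniform over admissible parameters.
Put $K=C_1+1$ and impose \eqref{range} with $\al_0$ small.
Then $A\ge\frac12c_1\al^{K-1}$, which gives the stated lower bound because $f(t_*)$ is bounded.

We may now write $(\vp,\psi)=A(\sin\theta,\cos\theta)$.
We choose $\theta(R\al)$ close to a fixed argument of the limiting vector in Lemma \ref{L:convergence}, and we set $\Theta=\theta(t_*)$.
This is a continuous function of the parameters.
The derivative $d\theta/ds$ equals \eqref{form} plus the term $f^2\rho\sin\theta/A$, which is $O(\al^{3K})$.
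Integrating over $[R\al,t_2]$ and $[t_2,t_*]$ gives \eqref{winding}.
\end{proof}

From now on, $\al_0$ is also small enough for Corollary \ref{C:edges} to apply.

\begin{lem}[Exit Side Lemma]
\label{L:side}
After decreasing $\al_0$, the following holds for parameters that satisfy \eqref{range}.
If $\Theta=j\pi$ for an integer $j$ and the solution exits, then $(-1)^j(x-y)>-1$ at the exit point.
\end{lem}

\begin{proof}
Let $\phi=(-1)^j\vp$, so that $\phi(t_*)=0$ and $\phi'(t_*)\ge\al^K$.
For $t\ge t_*$, equation \eqref{shape} reads
\[
\phi''=|\xi|\phi'-k\phi-(-1)^j\rho,\qquad\text{where } k\vp=(r_1-\rho)-r_0.
\]
Since $(r_1-\rho)/r_0=e^{2\vp}$, we have $0\le k\le2\max\{r_0,r_1-\rho\}$.
Consider any interval starting at $t_*$ on which
\begin{equation}
\label{sideconditions}
r_0\le1,\qquad r_1-\rho\le1,\qquad\rho\le\al^K.
\end{equation}
For as long as $0\le\phi\le\phi'$ and $\phi'\ge\al^K$, we have $\phi''\ge7\phi'$.
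These inequalities therefore persist, and on the whole interval
\begin{equation}
\label{growth}
\phi'(t)\ge\al^Ke^{t-t_*}.
\end{equation}
In the product case, \eqref{sideconditions} holds up to the exit time and $x-y=|\xi|\vp'$, so we are done.

In the Hopf case, we show that the solution exits while the soliton approximation is still accurate.
Let $I$ be the interval from $t_*$ to the earlier of the exit time and $t_*+\log p$.
Consider the initial part of $I$ on which $p/f_2^2\le2$.
There we have $U\le3$, so $0\le L_0\le2/|\xi|$ and $0\le\Delta\le6/|\xi|$.
Since $\xi=aL_0+3\Delta+(p+3)L_2$, we get $|L_2|\le\eps(|\xi|+3)$.
Then \eqref{riccati} gives $1\le|\xi|'\le C+C\eps\xi^2$, and so for large $p$,
\[
10+t-t_*\le|\xi|\le C\log p.
\]
Consequently,
\[
|\xi L_2|+\int_{t_*}^t|L_2|\le C\eps(\log p)^2,\qquad q(t)=q(t_*)\exp\int_{t_*}^t2\Delta\le C\eps(\log p)^{12}.
\]
In particular $p/f_2^2=1+o(1)$ as $p\to\infty$, so these estimates hold on all of $I$.

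It follows that $U=1+o(1)$ and $\rho=pq/f_2^2\le\eps^{1/2}\le\al^K$ on $I$.
Since $L_1\ge L_2$, we also have $f_1\ge(1-o(1))f_1(t_*)$.
By Corollary \ref{C:edges}, conditions \eqref{sideconditions} hold on $I$, and so does \eqref{growth}.
However, $|\vp'|=|L_0-\Delta-L_2|\le1$ on $I$, whereas $\al^Kp\ge p^{3/4}>1$.
Thus the solution exits before time $t_*+\log p$.
At the exit point, $x-y=|\xi|\vp'+o(1)$, and the claim follows.
\end{proof}

We can now produce one trapped solution for each turn of the angle $\Theta$.

\begin{prop}[Shooting Proposition]
\label{P:shoot}
Let $0<\al_1<\al_0$ satisfy $\nu\le\al_1^{4K}$.
Let $j$ be an even integer such that
\[
\max_{\be\in J}\Theta(\al_0,\be)<j\pi\qquad\text{and}\qquad(j+1)\pi<\min_{\be\in J}\Theta(\al_1,\be).
\]
Then there is a trapped solution whose parameters lie in $\mathcal R=[\al_1,\al_0]\times J$ and satisfy $j\pi\le\Theta\le(j+1)\pi$.
\end{prop}

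\begin{proof}
Let $Z\subset\mathcal R$ be the closed set where $j\pi\le\Theta\le(j+1)\pi$.
Suppose that every solution with parameters in $Z$ exits.
By Lemma \ref{L:exit} and Corollary \ref{C:edges}, the exit point $(x,y)$ is then a continuous function on the union of $Z$ and the two edges $\be=\be_0\pm\delta$.
By Tietze's theorem, $x+y-2$ extends to a continuous function $H_1$ on $\mathcal R$.
This function is negative on the edge $\be=\be_0-\delta$ and positive on the edge $\be=\be_0+\delta$.

On $Z\cap\{H_1=0\}$, the exit point is $(2,0)$ or $(0,2)$.
By Lemma \ref{L:side}, it is $(2,0)$ where $\Theta=j\pi$, and it is $(0,2)$ where $\Theta=(j+1)\pi$.
On the union of $\{H_1=0\}$ and the two edges $\al=\al_0$ and $\al=\al_1$, we may therefore define a continuous function by
\[
H_2=\begin{cases}2&\text{if }\Theta\le j\pi,\\ x-y&\text{on }Z,\\ -2&\text{if }\Theta\ge(j+1)\pi.\end{cases}
\]
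Extend $H_2$ continuously to $\mathcal R$.
It equals $2$ on the edge $\al=\al_0$ and $-2$ on the edge $\al=\al_1$.
By the Poincar\'e--Miranda theorem, $H_1$ and $H_2$ have a common zero.
This is impossible, since $H_2=\pm2$ wherever $H_1=0$.
\end{proof}

\section{Einstein metrics on spheres}
\label{S:spheres}

We now apply the preceding results in the Hopf case.
To tell the resulting metrics apart, we use Ziller's classification \cite{Zil}.
It states that a homogeneous Einstein metric on a sphere is homothetic to the round metric, to Jensen's metric on $S^{4k+3}$, or to the Bourguignon--Karcher metric on $S^{15}$.
In dimension at least two, all of these have positive sectional curvature \cite{Zil}.

\begin{thm}
\label{T:spheres}
There are absolute constants $c>0$ and $n_0$ such that, for every $n\ge n_0$, the sphere $S^n$ carries at least $c\log n$ pairwise non-homothetic inhomogeneous Einstein metrics of positive scalar curvature.
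If we write $n=a+4m+4$ with $a\in\{2,3,4,5\}$, then each of them is invariant under the linear cohomogeneity one action of $SO(a+1)\times Sp(m+1)Sp(1)$.
\end{thm}

\begin{proof}
Take $b=3$ and $p=4m$, so that $d=a+3\le8$.
There are only four values of $a$, so the constants in Section \ref{S:shoot} are absolute.
Let $\al_1=p^{-1/(4K)}$, which is less than $\al_0$ for large $n$.
By \eqref{winding},
\[
\Theta(\al_0,\cdot)\le C',\qquad\Theta(\al_1,\cdot)\ge c'\log p-C'
\]
with absolute constants $c',C'>0$.
Hence Proposition \ref{P:shoot} applies to at least $c\log n$ even integers $j$.
For each of them, Proposition \ref{P:closing} gives an invariant metric $g_j$ on $S^n$ with $\Ric g_j=g_j$.
The intervals $[j\pi,(j+1)\pi]$ are disjoint, so these metrics have distinct parameters $(\al,\be)$.
Since they have the same Einstein constant, it remains to show that they are inhomogeneous and that the isometry class of $g_j$ determines its parameters.

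The orbit $\{t=0\}\cong S^{4m+3}$ is the fixed point set of $SO(a+1)$, so it is totally geodesic.
Its Hopf fibers are totally geodesic round spheres of radius $\al$, which we may assume is less than $1$.
Thus $g_j$ has a sectional curvature equal to $\al^{-2}>1$.
A metric with $\Ric g=g$ and positive sectional curvature has all sectional curvatures at most $1$.
By Ziller's classification, $g_j$ is not homogeneous.

The orbits of the identity component of the isometry group of $g_j$ are therefore connected and have empty interior.
They are also unions of level sets of $t$, so they are exactly these level sets.
Only one of them has dimension $4m+3$.
Hence the isometry class of $g_j$ determines that of the metric $\al^2g_1+f_2(0)^2g_2$ on $S^{4m+3}$.

The Ricci eigenvalues of this metric are $r_1(0)>2$ and $r_2(0)=1+O(\eps)$.
The Hopf fibers are thus the leaves of the eigendistribution of the larger eigenvalue, and their radius determines $\al$.
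The volume then determines $f_2(0)$.
Finally, the relation $r_2(0)=1-(d+1)\eps\be$ determines $\be$.
\end{proof}

\begin{rem}
Fix $a$ and $j$, and let $m\to\infty$.
By \eqref{winding}, the parameter $\al$ of $g_j$ stays in a compact subinterval of $(0,\al_0]$.
A subsequence of the solutions therefore converges to a solution with $\eps=\rho=0$ that remains in the closed square after time $t_*$.
For this limit $L_0$, $L_1$ and $\xi'$ are bounded after $t_*$, so it is a complete shrinking soliton on $\R^{a+1}\times S^3$.
In this sense the metrics $g_j$ are elliptic counterparts of solitons of the type constructed in \cite{AK}.
\end{rem}

\begin{rem}
\label{R:finite}
In the Hopf case, the term $\rho$ in \eqref{shape} prevents $\vp\equiv0$ from being a solution.
Our argument detects the oscillation of $\vp$ only while its amplitude, which is bounded below by a power of $\al$, dominates this term of size $1/p$.
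This is the source of the logarithm.
We do not claim that the logarithmic rate is optimal.
\end{rem}

\section{Einstein metrics on products}
\label{S:products}

In the product case $\rho$ vanishes, so there is no lower restriction on $\al$.
We therefore obtain infinite sequences in a fixed dimension.
When $\ell\le9$ or $\ell$ is odd, infinitely many Einstein metrics on $S^\ell\times N$ can also be formed as products, using \cite{Boh} or \cite{LST}.
The main interest of the next theorem is thus in manifolds such as $S^\ell\times S^2$ with $\ell\ge10$ even.

\begin{thm}
\label{T:products}
Let $N$ be a closed Einstein manifold of positive scalar curvature with $2\le\dim N\le6$, and let $\ell\ge5$.
Then $S^\ell\times N$ carries infinitely many pairwise non-homothetic Einstein metrics of positive scalar curvature.
\end{thm}

\begin{proof}
Take $a=2$, $b=\dim N$ and $p=\ell-3\ge2$, so that $d\le8$ and $\nu=0$.
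By the lower bound in \eqref{winding}, Proposition \ref{P:shoot} applies to every sufficiently large even $j$, with $\al_1$ depending on $j$.
Proposition \ref{P:closing} gives metrics $g_j$ on $S^\ell\times N$ with $\Ric g_j=g_j$.
By the upper bound in \eqref{winding}, their parameters $\al_j$ tend to zero.
At $t=0$, a plane spanned by a radial direction and a direction tangent to $N$ has curvature
\[
-L_1'(0)=-\frac{(b-1)\al_j^{-2}-1}{a+1},
\]
which tends to $-\infty$.
Hence the $g_j$ represent infinitely many homothety classes.
\end{proof}

\appendix

\section{Computations and singular points}
\label{App}

We begin with the computational statements, and then we treat the singular points of the differential equations.

\begin{proof}[Proof of Lemma \ref{L:reduction}]
Let $\Sigma=ar_0+br_1+Q$.
Summing the equations for $L_0$, $L_1$ and $w$ gives $\xi'=-\xi^2+\Sigma-d\La$.
This shows that \eqref{riccati} and \eqref{constraint} are equivalent.
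Because $b=3$ or $\rho=0$, system \eqref{system} also gives
\[
\Sigma'=-2ar_0L_0-2br_1L_1-2w(\eps Q+\La).
\]
Therefore
\[
\mathcal C'=2\xi(-\xi^2+\Sigma-d\La)+2\xi(aL_0^2+bL_1^2+\eps w^2)+2\La\xi=-2\xi\mathcal C.
\]
For a metric \eqref{metric}, the definitions of $\rho$ and $r_2$ give
\[
\rho'=(2L_1-4L_2)\rho,\qquad r_2'=-2L_2r_2-12\eps\rho(L_1-L_2).
\]
These are the last two equations in \eqref{system}.
The other equations in \eqref{system}, together with \eqref{riccati}, are exactly \eqref{Einstein}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:shape}]
We have
\[
r_0=(d-1)f^{-2}e^{-2b\vp/d},\qquad r_1-\rho=(d-1)f^{-2}e^{2a\vp/d},\qquad aL_0^2+bL_1^2=dL^2+\tfrac{ab}{d}(\vp')^2.
\]
Subtracting the equation for $L_1$ from that for $L_0$ gives \eqref{shape}, and hence \eqref{planar}.
Substituting into \eqref{constraint} gives \eqref{size}.
Finally, $\partial E/\partial\vp=2\sigma(d-1)F(\vp)$, so \eqref{energy} follows from \eqref{shape}.
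\end{proof}

\begin{proof}[Proof of \eqref{uv}]
Let $K_1=-f''/f$ and $K_2=(1-(f')^2)/f^2$.
Then $L'=-K_1-L^2$ and $K_2'=2L(K_1-K_2)$.
For a cone solution, the equation for $L$ and equation \eqref{riccati} become
\[
K_1=wL+1-(d-1)K_2,\qquad w'=dK_1-\eps_*w^2-1.
\]
Since $\be_0=1-d\omega^2$, the first identity says that $v=K_1-K_2$.
Thus $u'=2Lv$.
The second identity becomes $w'=(d-1)v+wL-\eps_*w^2$.
Therefore
\[
v'=w'L+wL'-2dLv=-(d+1)Lv-w(K_1+\eps_*wL).
\]
Since $\omega^2=\eps_*\be_0$, we have $K_1+\eps_*wL=(1+\eps_*)v+(1+d\eps_*)u$, which proves \eqref{uv}.
At $t=0$ we have $K_1=K_2$ and $(d+1)w'=Q$.
Hence $v(0)=0$ and $dK_1(0)=1-\be$, so $u(0)=(\be_0-\be)/d$.
\end{proof}

All three of our singular points are covered by the following classical fact of Briot--Bouquet type.

\begin{lem}
\label{L:BB}
Let $\Phi$ be a real analytic vector field near $0\in\R^k$ with $\Phi(0)=0$.
Assume that $\R^k=W_+\oplus W_-$, where $D\Phi(0)=2\,\mathrm{Id}$ on $W_+$, and where $W_-$ is invariant with spectrum in the open left half-plane.
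Then there is an analytic map $\Psi(\zeta)=\zeta+O(|\zeta|^2)$, defined near $0\in W_+$, such that the solutions of $tY'=\Phi(Y)$ with $Y(0+)=0$ are exactly the curves $\Psi(t^2\zeta)$ with $\zeta\in W_+$.
If $\Phi$ depends analytically on a parameter and $D\Phi(0)$ is fixed, then $\Psi$ depends continuously on that parameter.
\end{lem}

\begin{proof}
We solve $2D\Psi(\zeta)\zeta=\Phi(\Psi(\zeta))$ in power series.
The term of degree $i\ge2$ is obtained from the lower terms by inverting $2i\,\mathrm{Id}-D\Phi(0)$.
These inverses are uniformly bounded, so the method of majorants gives convergence, locally uniformly in the parameter.
The image of $\Psi$ is the local unstable manifold of the hyperbolic equilibrium $0$.
It therefore contains the germ of every solution that tends to $0$ as $\log t\to-\infty$.
\end{proof}

Suppose that a sphere of dimension $D\ge2$ and radius $\bar f$ collapses at $t=0$.
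Put $B=\log(\bar f/t)$ and $X=tB'$.
In each application below, there are further vectors of unknowns $\mu$ and $z$ for which the equations take the form
\begin{equation}
\label{pattern}
\begin{aligned}
tB'&=X, & tX'&=(1+X)(1-t\xi)+(D-1)e^{-2B}-t^2\La,\\
t\mu'&=(1-t\xi)\mu+(\text{linear in }z),\qquad & tz'&=2z+(\text{bilinear in }\mu,z).
\end{aligned}
\end{equation}
Here $t\xi=D(1+X)+(\text{linear in }\mu)$, and $t^2\La$ is one of the components of $z$.
The linearization at the origin is block triangular.
The $z$-block is $2\,\mathrm{Id}$, the $\mu$-block is $(1-D)\,\mathrm{Id}$, and the $(B,X)$-block has eigenvalues $-1$ and $2-2D$.
Thus Lemma \ref{L:BB} applies.
The solutions that tend to the origin are analytic in $t^2$, and they are parametrized by $\lim_{t\to0}z/t^2$.

\begin{proof}[Proof of Lemma \ref{L:ivp}, and existence and uniqueness of cone solutions]
For Lemma \ref{L:ivp}, apply \eqref{pattern} with
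\[
D=a,\qquad\bar f=f_0,\qquad\mu=(tL_1,tw),\qquad z=t^2(f_1^{-2},Q,\rho,\La).
\]
The parameter $\eps$ occurs only in the bilinear terms.
For cone solutions, apply it with
\[
D=d,\qquad\bar f=f,\qquad\mu=tw,\qquad z=t^2(Q,\La).
\]
In both cases $\mathcal C=O(t^{-2})$ and $\xi=D/t+O(t)$.
Since $\mathcal C'=-2\xi\mathcal C$ and $D\ge2$, it follows that $\mathcal C\equiv0$.
\end{proof}

\begin{lem}[Smoothness at the far end]
\label{L:far}
Consider a solution of \eqref{Einstein} near $t=T$, and let $\tau=T-t$.
Suppose that $f_i/\tau\to1$ and $\tau L_i\to-1$ for the collapsing functions of Proposition \ref{P:closing}.
Suppose also that the remaining functions have finite positive limits and satisfy $\tau L_i\to0$.
Then $g$ extends smoothly across $\tau=0$.
\end{lem}

\begin{proof}
The equations are invariant under reversal of $t$, so we use $\tau$ as the independent variable and denote its derivative by a dot.
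Let $\mu$ consist of the quantities $\tau\dot f_i/f_i$ for the non-collapsing functions.
Let $z$ consist of $\tau^2\La$ and the corresponding quantities $\tau^2/f_i^2$.
In the product case, \eqref{pattern} holds with $\bar f=f_2$ and $D=p$.

In the Hopf case, take $D=p+3$ and $\bar f=(f_1^3f_2^p)^{1/D}$.
We add the unknowns $\chi=\log(f_1/f_2)$ and $\tau\dot\chi$.
The equation for $X$ changes only by an analytic term of order $\chi^2$.
Since $\tau^2(r_1-r_2)=2(D+1)\chi$ to first order, the new block of the linearization is
\[
\tau\frac{d}{d\tau}(\tau\dot\chi)=(1-D)\,\tau\dot\chi+2(D+1)\chi.
\]
It is uncoupled from the other blocks, and its eigenvalues are $2$ and $-D-1$.
So Lemma \ref{L:BB} still applies.

In both cases, the non-collapsing functions and the quotients $f_i/\tau$ of the collapsing ones are analytic in $\tau^2$.
This gives smoothness in the product case.
In the Hopf case, let $\tau=|\zeta|$ for $\zeta\in\R^{4m+4}$.
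Let $g_E$ be the Euclidean metric, and let $I_1,I_2,I_3$ be the complex structures that define the Hopf fibration.
Then
\[
d\tau^2+f_1^2g_1+f_2^2g_2=g_E+\frac{f_2^2-\tau^2}{\tau^4}\big(\tau^2g_E-\langle\zeta,d\zeta\rangle^2\big)+\frac{f_1^2-f_2^2}{\tau^4}\sum_{i=1}^3\langle I_i\zeta,d\zeta\rangle^2.
\]
Both coefficients are analytic in $\tau^2$, so the metric is smooth.
\end{proof}

\end{document}
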